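\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\def\p{\mathbb P}\def\E{\mathbb E}\def\Q{\mathbb Q}\def\M{\mathbb M}
\def\Z{\mathbb Z}\def\R{\mathbb R}\def\G{\mathcal G}\def\F{\mathcal F}
\def\ee{\mathrm e}\def\Var{\operatorname{Var}}\def\PD{\mathrm{PD}}

\title[Replica symmetry breaking for the integer-valued GFF]{One-step replica symmetry breaking for the two-dimensional integer-valued Gaussian free field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\footnotesize\noindent{\bfseries Abstract.}
We study the Gibbs measure whose energy landscape is the integer-valued Gaussian free field on a square of $\Z^2$. Throughout the rough phase, the roughening point included, we prove one-step replica symmetry breaking below the freezing temperature. Every limit of the Gibbs weights is a mixture of Poisson-Dirichlet laws with log-periodically modulated intensity. The effect of the modulation on the overlaps is exponentially small in the temperature. Gaussian integration by parts is replaced by an exact identity, obtained by reflecting the surface between two level loops.\par}

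\section{Introduction}

\subsection{The model}
Let $V_N=\{1,\dots,N\}^2$ and $J>0$. The \emph{integer-valued Gaussian free field}, or discrete Gaussian model, is the random function $\phi:\Z^2\to\Z$ that vanishes outside $V_N$ and has law
\[
\p(\phi)\propto\exp\Big(-\frac J2\sum_e(\nabla_e\phi)^2\Big),
\]
where $e$ runs over the nearest-neighbour edges. The model is \emph{rough} if the variance of the height at the centre of $V_N$ is unbounded in $N$. Fr\"ohlich and Spencer \cite{FS} proved roughness for small $J$. The rough phase is an interval $(0,J_c]$, and in it the variance is at least $c\log N$; the inclusion of $J_c$ and this bound are due to Lammers \cite{L}. We assume throughout that $0<J\le J_c$.

The integer constraint changes the size of the fluctuations. Take the model with free boundary conditions on an $L\times L$ square, and let $a_L$ be $L^{-2}$ times the variance of the sum of $\nabla_e\phi$ over the horizontal edges. Set
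\begin{equation}\label{g}
a=\lim_{L\to\infty}a_L,\qquad g=\frac a{2\pi},\qquad \beta_c=\frac2{\sqrt g}.
\end{equation}
We will see that the limit exists and that $\Var\phi_v\le(g+o(1))\log N$. Hence $g>0$ in the rough phase. The variance bounds of \cite{FS,W} show that $\beta_c\to0$ as $J\to0$.

\subsection{Main results}
The \emph{Gibbs measure} at inverse temperature $\beta>0$ and the \emph{overlap} of two points of $V_N$ are
\[
\G(v)=\G_{\beta,N}(v)=\frac{\ee^{\beta\phi_v}}{\sum_{v'\in V_N}\ee^{\beta\phi_{v'}}},\qquad
q(v,v')=1-\frac{\log(1\vee|v-v'|_\infty)}{\log N}.
\]
For the real-valued free field, $q$ is the leading order of the normalized covariance in the bulk. Write $x_{\beta,N}(r)=\E\,\G^{\times2}\{q(v,v')\le r\}$.

Derrida and Spohn \cite{DS} and Carpentier and Le Doussal \cite{CLD} predicted that log-correlated landscapes freeze like the random energy model (REM). For the real-valued field, Arguin and Zindy \cite{AZ1,AZ2} proved that $x_{\beta,N}(r)\to\beta_c/\beta$ for $\beta>\beta_c$ and $0<r<1$, and that the overlaps have Poisson-Dirichlet statistics. Biskup and Louidor \cite{BL} then obtained the limit of the Gibbs measure itself; see \cite{MRV} for fields in the continuum. All these proofs rest on the Gaussian structure.

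The integer-valued field is the standard model of a rough crystal surface, and much less is known about its extremes. Its maximum has order $\log N$ for small $J$ \cite{W}. Gaussian limits were proved for small $J$ by Bauerschmidt, Park and Rodriguez \cite{BPR} and Park \cite{P}, and throughout the rough phase in \cite{O1}. Such limits do not determine the low-temperature Gibbs weights, which depend on differences of order one between the highest values. Biskup and Huang \cite{BH} found the extremal process of the \emph{hierarchical} model, strictly above its critical temperature. Nor can the Gaussian answer be taken for granted: Derrida and Mottishaw \cite{DM} showed that in a REM with integer energies the overlaps differ from the predictions of Parisi's scheme.

Our first result is one-step replica symmetry breaking on $\Z^2$, in the whole rough phase. Let $B(v,R)=\{v':|v'-v|_\infty\le R\}$. Let $\Q$ be the joint law of $\phi$ and of a point $v$ sampled from $\G$, and put $w_N(r)=\G(B(v,N^r))$.

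\begin{theorem}\label{T1}
Let $0<J\le J_c$ and $\beta>0$. For every $0<r<1$,
\begin{equation}\label{id}
\lim_{N\to\infty}\Q\left[\frac1{\ee^{2\beta}-(\ee^{2\beta}-1)w_N(r)}\right]=\ee^{-2\min(\beta,\beta_c)}.
\end{equation}
If $\beta\le\beta_c$, then $x_{\beta,N}(r)\to1$. If $\beta>\beta_c$, then $x_{\beta,N}(r')-x_{\beta,N}(r)\to0$ for all $0<r<r'<1$, and
\begin{equation}\label{bounds}
0<\frac{\ee^{2\beta_c}-1}{\ee^{2\beta}-1}\le\liminf_{N\to\infty}x_{\beta,N}(r)\le\limsup_{N\to\infty}x_{\beta,N}(r)\le\frac{1-\ee^{-2\beta_c}}{1-\ee^{-2\beta}}<1 .
\end{equation}
\end{theorem}

Thus, for $\beta>\beta_c$, the overlap is asymptotically $0$ or $1$, and both values occur. A size-biased weight $w$ of the Poisson-Dirichlet law $\PD(\alpha)$ satisfies $E[1/(t-(t-1)w)]=t^{-\alpha}$ for all $t>0$. Equation \eqref{id} is this identity for $\alpha=\beta_c/\beta$ and $t=\ee^{2\beta}$.

The second result describes any number of replicas. Let $0<\alpha<1$ and let $\vartheta$ be a nonzero $2\beta$-periodic Radon measure on $\R$. Let $(y_k)$ be a Poisson process with intensity $\ee^{-\alpha y}\vartheta(dy)$. We write $\PD(\alpha,\vartheta)$ for the law of the weights $\ee^{y_k}/\sum_j\ee^{y_j}$ in decreasing order. Lebesgue measure gives $\PD(\alpha)$, and measures carried by a lattice give the weights of a REM with integer energies.

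\begin{theorem}\label{T2}
Let $0<J\le J_c$, $\beta>\beta_c$ and $\alpha=\beta_c/\beta$. Every sequence $N\to\infty$ has a subsequence along which, for all $s\ge2$ and all continuous functions $F$ of the overlaps $q_{ll'}=q(v_l,v_{l'})$ of $s$ replicas,
\begin{equation}\label{lim}
\E\,\G^{\times s}\big(F(q_{ll'})\big)\longrightarrow E\Big[\sum_{k_1,\dots,k_s}\xi_{k_1}\cdots\xi_{k_s}F(\delta_{k_lk_{l'}})\Big],
\end{equation}
where the law of $\xi$ is a mixture over $\vartheta$ of the laws $\PD(\alpha,\vartheta)$. If moreover $\beta\le1$, the right side differs from its value for $\PD(\alpha)$ by at most
\[
C_s\|F\|_\infty\,\beta^{1-s}\ee^{-\pi^2/\beta},
\]
where $C_s$ depends only on $s$.
\end{theorem}

In particular, exact Poisson-Dirichlet statistics emerge when $N\to\infty$ and then $J\to0$, with $\beta/\beta_c$ fixed. The theorem does not identify the law of $\vartheta$. In view of \cite{DM,BH}, one expects $\vartheta$ to be non-uniform, to have period $\beta$, and to oscillate with $N$, so that subsequences are unavoidable. These three points are not proved here.

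As in \cite{AZ2}, which adapts an idea of Bovier and Kurkova \cite{BK}, we deduce the overlaps from first-order information on the free energy. The link there is Gaussian integration by parts. Ours is as follows. Inside a loop on which the surface equals $j$, a second loop at level $j+1$ and a second loop at level $j-1$ are exchanged by reflection. Passing from the first to the second lowers a whole cluster by $2$, which changes its Gibbs weight by an explicit M\"obius map. On the other hand, a law of large numbers over the scales gives the frequencies of the two kinds of loops around a sampled point. Comparing the two computations gives \eqref{id}. No rate of convergence to the Gaussian field is needed, which is why the argument reaches $J_c$.

Section \ref{S2} introduces the loops and states the estimates we need. Theorems \ref{T1} and \ref{T2} are proved in Sections \ref{S3} and \ref{S4}. The free energy is computed in Section \ref{S5}, and the exponential moments in the appendix.

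\section{The multiscale decomposition and level loops}\label{S2}

Put $n=\log_2N$ and $\kappa=g\log2$, so that $\beta_c^2\kappa/2=\log4$. Write $B_k=B_k(v)=B(v,2^k)$. Constants may depend on $J$ and $\beta$.

\subsection{Averages}
A \emph{network} is a finite connected graph with conductances $c_e>0$. Its field is an integer-valued function on the vertices, defined up to an additive integer, with weight $\exp(-\frac12\sum c_e(\nabla_e\phi)^2)$. Zero boundary conditions correspond to gluing the boundary into one vertex. A network \emph{contains} $B_k$ if this box, with conductances $J$, is a subgraph, and only the vertices on its sides have further edges.

Fix a smooth radial probability density $\chi$ supported in $\{4/5\le|z|\le9/10\}$, and let $\chi_k(z)=4^{-k}\chi(2^{-k}z)$. With $[z]$ the vertex nearest to $z$, define
\[
A_k=A_k(v)=\int\phi_{[z]}\,\chi_k(z-v)\,dz .
\]
Then $A_{-1}=\phi_v$. For $k\ge5$, $A_k$ is an average over $B_k\setminus B_{k-1}$ with weights at most $C4^{-k}$. Given scales $k_0>\dots>k_d\ge-1$, consider
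\begin{equation}\label{X}
X=\sum_{i=1}^dt_i(A_{k_i}-A_{k_{i-1}}).
\end{equation}
Let $u_X$ be the compactly supported radial solution of $-\Delta u_X=\sum t_i(\chi_{k_i}-\chi_{k_{i-1}})$, translated to $v$. Then $X=\sum_e\theta_e\nabla_e\phi$, where $\theta_e$ is the flux of $\nabla u_X$ through the edge dual to $e$. The energy $\mathcal E(X)=\int|\nabla u_X|^2$ satisfies
\begin{equation}\label{energy}
a\,\mathcal E(X)=\kappa\sum_it_i^2(k_{i-1}-k_i)+O(d\max_i t_i^2).
\end{equation}

\begin{proposition}\label{mom}
\emph{(a)} Let $\eta,\Lambda>0$. In every network containing $B_{k_0}$, for $|t_i|\le\Lambda$, $t\in\R$ and $k'<k\le k_0$,
\[
\log\E\,\ee^X\le\tfrac12(a+\eta)\mathcal E(X)+C_{\eta,\Lambda},\qquad
\log\E\,\ee^{t(A_{k'}-A_k)}\le Ct^2(k-k').
\]
The same holds for a field with zero boundary conditions and conductances at least $J$ on any finite subset of $\Z^2$, extended by zero.

\emph{(b)} There are numbers $\epsilon_\ell\to0$ with the following property. Fix the differences $k_{i-1}-k_i$ and let $k_0\to\infty$. Uniformly over the networks containing $B_{k_0+\ell}$, and locally uniformly in the $t_i$,
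\[
\tfrac12(a-\epsilon_\ell)\mathcal E(X)-o(1)\le\log\E\,\ee^X\le\tfrac a2\mathcal E(X)+o(1).
\]
\end{proposition}

In $V_N$ we have $A_{\lceil n\rceil+2}=0$. So (a) gives, for each fixed $t$ and uniformly in $v\in V_N$,
\begin{equation}\label{one}
\E\,\ee^{t\phi_v}\le N^{gt^2/2+o(1)}.
\end{equation}
With Lemma \ref{ineq}(a), this gives the variance bound stated after \eqref{g}. We also need the free energy.

\begin{theorem}\label{free}
Let $D_N$ be either $V_N$ or $V_N\cap NS$, for a fixed square $S\subset(0,1)^2$. In probability,
\[
\frac1{\log N^2}\log\sum_{v\in D_N}\ee^{\beta\phi_v}\longrightarrow f(\beta):=
\begin{cases}1+\beta^2/\beta_c^2,&\beta\le\beta_c,\\ 2\beta/\beta_c,&\beta\ge\beta_c.\end{cases}
\]
\end{theorem}

\subsection{Level loops}
Following \cite{Lu,AHPS}, view each edge $e$ as an interval of length $1/c_e$, and interpolate $\phi$ by independent Brownian bridges. The strong Markov property and the reflection principle for the bridges give two standard facts.
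\begin{itemize}
\item[(M)] Explore the field along the edges, stopping wherever a level $j\in\Z$ is reached. If the unexplored set has boundary value $j$ everywhere, then, given the explored part, $\phi-j$ on it is a field with zero boundary conditions. Its shortened edges have increased conductances.
\item[(S)] With zero boundary conditions, given $|\phi|$, the signs of the components of $\{\phi\ne0\}$ are independent and uniform.
\end{itemize}

A \emph{window} around $v$ is a pair of scales $(k,k')$ with $k'\ge5$ and \emph{length} $k-k'\ge4$. For an integer $T\ge1$, the window is \emph{$T$-cut} if every path from a vertex outside $B_{k-1}$ to a vertex of $B_{k'}$ meets the level
\[
j=\lfloor A_k\rfloor+T .
\]
In that case, reveal the field outside $B_{k-1}$ and explore inwards until level $j$ is reached. The unexplored set $W$ is called the \emph{region} of the cut. Its vertices lie in $B_{k-1}$, and it is a network containing $B_{k'}$. By (M), $\phi-j$ has zero boundary conditions on $W$.

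The next lemma says that a rise of the averages forces a cut. It is important that the bound does not depend on the rest of the network.

\begin{lemma}\label{sep}
In every network containing $B_k$,
\[
\p\big(A_{k'}-A_k\ge2T\text{ and }(k,k')\text{ is not $T$-cut}\big)\le C\sqrt{k-k'}\;\ee^{-cT^2}.
\]
\end{lemma}

\begin{proof}
We may assume $T\ge4$. Let $\M$ be the infinite measure obtained by adding to the field an integer constant distributed according to counting measure. Its restriction to $\{\lfloor A_k\rfloor=-T\}$ is the law of $\phi-j$. Also $\M(|A|\le u)\le2u+2$ for $A\in\{A_k,A_{k'}\}$.

Call \emph{clusters} the components of $\{\phi\ne0\}$; a vertex at height zero counts as its own cluster. Let $O$ be the set of vertices outside $B_{k-1}$, and $\Gamma$ the set of vertices at distance $2^{k-2}$ from $v$. A cluster is \emph{crossing} if it meets $O$ and $B_{k'}$. It then meets $\Gamma$.

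Put $S=T(1+\sqrt{k-k'})$. By the second bound of Proposition \ref{mom}(a), we may discard the event $|A_{k'}|>S$ at a cost $2\ee^{-cT^2}$. It remains to bound the $\M$-measure of
\[
\mathcal A=\{-S\le A_k\le1-T,\ \ T\le A_{k'}\le S,\ \text{ some cluster is crossing}\}.
\]
Write $A[\mathcal C]$ for the contribution of a cluster $\mathcal C$ to $A$. Say that $\mathcal C$ \emph{dominates} $A$ if $|A-A[\mathcal C]|\le T/3$ and $|A[\mathcal C']|\le T/3$ for every other cluster $\mathcal C'$. On $\mathcal A$, each of the two averages is dominated by at most one cluster, and that cluster has the sign of the average.

Consider an exploration which reveals the clusters of a list of vertices, one at a time, and stops at some cluster $\mathcal C$. Say that it \emph{succeeds} for $A_k$ if $\mathcal C$ meets $O$ and $\Gamma$ and no earlier cluster meets $O$. Define success for $A_{k'}$ in the same way, with $B_{k'}$ in place of $O$. We claim that, for either average $A$,
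\begin{equation}\label{dom}
\M(\text{success for }A,\ |A|\le S,\ \mathcal C\text{ does not dominate }A)\le CS\ee^{-cT^2}.
\end{equation}

Take $A=A_k$; for $A_{k'}$, replace $B_k$ by $B_{k'+1}$ below. On success, $A-A[\mathcal C]$ is a linear function of the unexplored field, which has zero boundary conditions. The cluster $\mathcal C$ contains a lattice path in $B_k$ of diameter at least $2^{k-2}$. A function $h$ vanishing on this path has a zero in a positive fraction of the rows, or of the columns, of $B_k$. Therefore $4^{-k}\sum_{B_k}h^2\le C\sum_{B_k}(\nabla h)^2$. By Lemma \ref{ineq}(a), conditionally on the exploration,
\[
\p(|A-A[\mathcal C]|>t)\le2\ee^{-ct^2}.
\]
By (S) and L\'evy's inequality, twice this bound holds for $\max_{\mathcal C'\ne\mathcal C}|A[\mathcal C']|$. It also follows that
\[
\M(\text{success},\ |A[\mathcal C]|\le u)\le2\M(|A|\le u+C)\le C'(u+1).
\]
So the case $|A[\mathcal C]|\le2S$ contributes at most $CS\ee^{-cT^2}$ to \eqref{dom}. The case $|A[\mathcal C]|\in(u,u+1]$, with $u\ge2S$, forces $|A-A[\mathcal C]|\ge u/2$ and contributes at most $Cu\ee^{-cu^2}$. Summing proves \eqref{dom}.

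Now run three explorations: from $B_{k'}$ until a cluster $\mathcal C_1$ meets $O$; from $O$ until a cluster $\mathcal C_2$ meets $B_{k'}$; and from $\Gamma$ until a cluster $\mathcal C_3$ meets $O\cup B_{k'}$. Suppose that $\mathcal A$ occurs and that none of the corresponding events in \eqref{dom} does. Then $\mathcal C_1$ dominates $A_k$ and is negative, while $\mathcal C_2$ dominates $A_{k'}$ and is positive. Both are crossing. If $\mathcal C_3$ meets $O$, it dominates $A_k$, so $\mathcal C_3=\mathcal C_1$. It then meets $B_{k'}$ too, so it dominates $A_{k'}$ and equals $\mathcal C_2$. This contradicts the signs. The case where $\mathcal C_3$ meets $B_{k'}$ is symmetric. Hence $\M(\mathcal A)\le CS\ee^{-cT^2}$, and the factor $T$ in $S$ is absorbed by decreasing $c$.
\end{proof}

\section{Proof of Theorem \ref{T1}}\label{S3}

Throughout this section, $\lambda=\min(\beta,\beta_c)$. The measure $\Q$ is extended to include the bridges.

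\subsection{The Gibbs measure and exponential tilting}
By \eqref{one}, $\E\,\ee^{\lambda\phi_v}\le N^{2f(\lambda)-2+o(1)}$. An event that saves a power of $N$ in this bound is invisible to the Gibbs measure.

\begin{lemma}\label{transfer}
If events $\mathcal A_v$ satisfy $\sum_v\E[\ee^{\lambda\phi_v};\mathcal A_v]\le N^{2f(\lambda)-c}$ for some $c>0$ and all large $N$, then $\Q(\mathcal A_v)\to0$.
\end{lemma}

\begin{proof}
Note that $\beta f(\lambda)/\lambda=f(\beta)$. By Markov's inequality, with probability tending to one,
\[
\sum_v\ee^{\beta\phi_v}1_{\mathcal A_v}\le\Big(\sum_v\ee^{\lambda\phi_v}1_{\mathcal A_v}\Big)^{\beta/\lambda}\le N^{2f(\beta)-c/2}.
\]
Compare with Theorem \ref{free}.
\end{proof}

Fix $0<r<r'<1$. Call $v$ a \emph{bulk point} if $B(v,2N^{r'})\subset V_N$. There are $O(N^{1+r'})$ other points, so by Lemma \ref{transfer} the sampled point is a bulk point with probability tending to one.

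\subsection{Loops around a sampled point}
Fix a large integer $m$, and set
\[
k_i=\lfloor r'n\rfloor-im\quad(0\le i\le2I),\qquad I=\lfloor(k_0-rn)/(2m)\rfloor .
\]
The windows $(k_i,k_{i+1})$ are called \emph{elementary}. Let $\sigma=\lambda\kappa/2$. A window $(k,k')$ of length $\ell$ is \emph{steep} if $A_{k'}-A_k\ge\sigma\ell$. In this section, \emph{cut} means $\lfloor\sigma\ell/2\rfloor$-cut.

\begin{lemma}\label{many}
For every $\delta>0$ and all large $m$, with $\Q$-probability tending to one, all but at most $\delta I$ of the elementary windows around $v$ are steep and cut.
\end{lemma}

\begin{proof}
Let $\delta'=\delta(r'-r)/20$, and let $v$ be a bulk point.

\emph{Windows that are not steep.} Consider a family of non-overlapping windows with endpoints among the $k_i$ and total length $D\ge\delta'n$. There are at most $3^{n/m}$ such families. If none of the windows is steep, then
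\[
\lambda\phi_v\le X+\tfrac12\lambda\sigma D,
\]
where $X$ has the form \eqref{X}, runs from scale $\lceil n\rceil+2$ to scale $-1$, and has coefficient $\lambda/2$ on the windows and $\lambda$ elsewhere. By Proposition \ref{mom}(a) and \eqref{energy}, the expectation of $\ee^{\lambda\phi_v}$ on this event is at most
\[
\exp\Big(\frac{\kappa\lambda^2}2n-\frac{\kappa\lambda^2}8D+C\eta n+\frac{Cn}m+C_\eta\Big).
\]
We have $\ee^{\kappa\lambda^2n/2}=N^{2f(\lambda)-2}$. Take $\eta$ small and $m$ large. By Lemma \ref{transfer}, with $\Q$-probability tending to one, every family of non-steep windows has total length less than $\delta'n$.

\emph{Windows that are not cut.} We go through the scales in rounds. A round starts at a scale $k$, in a network containing $B_k$; the first starts at $k_0$, in $V_N$. It tests consecutive windows of lengths $m,2m,4m,\dots$ until one of them is cut. The next round starts at the lower end of that window, in the region of the cut. The procedure ends when the next window would go below $k_{2I}$.

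For each round, let $\ell^*$ be the length of the last window found not to be cut, with $\ell^*=0$ if there is none. A round with $\ell^*=0$ consists of one cut elementary window. Any other round covers a length at most $4\ell^*$, counting the untested remainder for the last round. So at most $4\sum\ell^*/m$ elementary windows are not cut.

Let $\ell^{**}=\ell^*$ if the corresponding window is steep, and $\ell^{**}=0$ otherwise. This variable is determined by the field outside the region of the next round. Lemma \ref{sep} applies conditionally on the past at the start of each round. For any $K$ and all large $m$, it gives
\[
\E[\ee^{K\ell^{**}}\mid\text{past}]\le1+\sum_{\ell\ge m}C\sqrt\ell\,\ee^{K\ell-c\ell^2}\le2 .
\]
Hence $\p(\sum\ell^{**}>\delta'n)\le2^n\ee^{-K\delta'n}$, which is smaller than any prescribed power of $N$ if $K$ is large. By the Cauchy-Schwarz inequality, \eqref{one} and Lemma \ref{transfer}, $\Q(\sum\ell^{**}>\delta'n)\to0$.

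The first part bounds both $\sum(\ell^*-\ell^{**})$ and the total length of the non-steep elementary windows by $\delta'n$. Altogether at most $9\delta'n/m\le\delta I$ elementary windows are bad.
\end{proof}

\subsection{A discrete substitute for the Bovier-Kurkova technique}
For $0\le i\le I$, let $B^i=B_{k_{2i}}(v)$, and let $\F_i$ be generated by the field on the edges not contained in $B^i$.

Let $v$ be a bulk point and $i<I$. Suppose that $(k_{2i},k_{2i+1})$ is cut, with level $j$ and region $W$. Explore $W$ from its boundary until level $j+1$ is reached, and call $W^+$ the unexplored set. Define $W^-$ in the same way with level $j-1$. These are the complements of first passage sets in the sense of \cite{ALS}. Let $\varepsilon_i^\pm$ be the indicator that the window is cut and $B^{i+1}\subset W^\pm$. It is $\F_{i+1}$-measurable. If $v$ is not a bulk point, put $\varepsilon_i^\pm=0$.

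\begin{lemma}\label{refl}
Let $\phi^{\rm in}$ be the restriction of $\phi$ to the vertices of $B^{i+1}$. For every $F\ge0$,
\[
\E[\varepsilon_i^-F(\phi^{\rm in})\mid\F_i]=\E[\varepsilon_i^+F(\phi^{\rm in}-2)\mid\F_i].
\]
\end{lemma}

\begin{proof}
Condition on $W$ and on the field outside $W$, which includes $\F_i$. The reflection $\phi\mapsto2j-\phi$ in $W$ preserves the law and exchanges $W^+$ and $W^-$. So these two sets have the same law. By (M), given $W^\pm$, the field $\phi-(j\pm1)$ has zero boundary conditions on $W^\pm$. Thus $(W^+,\phi-j-1)$ and $(W^-,\phi-j+1)$, with the fields restricted to these sets, have the same law.
\end{proof}

We use this identity twice. The first use gives the frequencies of the loops: for $\delta>0$ and all large $m$, with $\Q$-probability tending to one,
\begin{equation}\label{lln}
\frac1I\sum_{i<I}\varepsilon_i^+\ge1-\delta,\qquad\Big|\frac1I\sum_{i<I}\varepsilon_i^--\ee^{-2\lambda}\Big|\le2\delta .
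\end{equation}
Indeed, suppose that both elementary windows between $B^i$ and $B^{i+1}$ are steep and cut. The level of the second cut is then at least $j+1$. Every path from $\partial W$ to $B^{i+1}$ meets this level, so $\varepsilon_i^+=1$. The first inequality now follows from Lemma \ref{many}. Next, under the probability measure proportional to $\ee^{\lambda\phi_v}d\p$, Lemma \ref{refl} shows that the variables $\varepsilon_i^--\ee^{-2\lambda}\varepsilon_i^+$ are martingale differences. By Azuma's inequality, their sum exceeds $\delta I$ in absolute value with probability at most $2\ee^{-\delta^2I/2}$, a negative power of $N$. Lemma \ref{transfer} gives the second inequality.

For the second use, we remove the annulus $B^i\setminus B^{i+1}$ from the partition function. For every $v\in V_N$, define
\[
d_i(v)=\G(B^i\setminus B^{i+1}),\qquad\widehat\G_i(v)=\frac{\G(v)}{1-d_i(v)},\qquad\widehat w_i=\frac{\G(B^{i+1})}{1-d_i(v)}.
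\]
Then $\widehat\G_i\ge\G$ and $w_N(r)\le\widehat w_i\le w_N(r')$.

\begin{lemma}\label{annulus}
As $N\to\infty$, $\ \frac1I\sum_{i<I}\E\sum_v\big(\widehat\G_i(v)-\G(v)\big)\to0$.
\end{lemma}

\begin{proof}
Write $R_i=2^{k_{2i}}$, so that $R_{i+1}=4^{-m}R_i$. When $d_i(v)\le1/2$ we have $\widehat\G_i(v)-\G(v)\le2\G(v)d_i(v)$. As $\sum_id_i(v)\le1$, these terms add up to at most $2$.

Let $U_i=\{v:d_i(v)>1/2\}$, and let $B(z,R_*)$ be a box of smallest radius with Gibbs mass larger than $1/2$. If $v\in U_i$, then $R_i\ge R_*$, the box $B^i$ meets $B(z,R_*)$, and $B^{i+1}$ does not contain $B(z,R_*)$. Hence
\[
R_{i+1}-R_*<|v-z|_\infty\le2R_i .
\]
On a set of diameter at most $R_{i+1}$, the sum of $\widehat\G_i$ is at most $1$. So $\widehat\G_i(U_i)\le C_m$ for every $i$.

For all but at most two of the indices with $U_i\ne\emptyset$, we have $R_*\le R_{i+1}/2$. Put $\omega(R)=\G(B(z,R)^c)$. For these indices, $1-d_i(v)\ge\omega(3R_i)$ on $U_i$, and therefore
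\[
\widehat\G_i(U_i)\le\min\Big(C_m,\ \frac{\omega(R_{i+1}/2)}{\omega(3R_i)}-1\Big)\le C_m'\log\frac{\omega(R_{i+1}/2)}{\omega(3R_i)} .
\]
Each radius lies in at most two of the intervals $[R_{i+1}/2,3R_i]$. Thus
\[
\sum_{i<I}\sum_v\big(\widehat\G_i(v)-\G(v)\big)\le C_m''\big(1+\log(1/\omega(3R_0))\big).
\]
Fix two squares in $(0,1)^2$ at positive distance. For large $N$, the box $B(z,3R_0)$ misses one of their dilates. By Theorem \ref{free}, $\log(1/\omega(3R_0))/\log N\to0$ in probability. So the left side divided by $I$ tends to zero in probability. It is also bounded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Let
\[
\Psi(w)=\frac1{\ee^{2\beta}-(\ee^{2\beta}-1)w},\qquad0\le w\le1 .
\]
This function is convex, its derivative is bounded below by a positive constant, and it goes from $\ee^{-2\beta}$ to $1$.

The variables $\widehat\G_i(v)$ and $\widehat w_i$ depend only on the heights outside $B^i$ and on $\phi^{\rm in}$. Lowering $\phi^{\rm in}$ by $2$ multiplies both by $\Psi(\widehat w_i)$. Let $h$ be bounded, and let $H_i\in[0,1]$ be $\F_i$-measurable; $H_i$ may depend on $v$. Apply Lemma \ref{refl} to $\widehat\G_i(v)h(\widehat w_i)H_i$, sum over $v$, and average over $i$. By Lemma \ref{annulus} we may replace $\widehat\G_i$ by $\G$ on both sides. This gives
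\begin{equation}\label{key}
\frac1I\sum_{i<I}\Q\big[\varepsilon_i^-\,h(\widehat w_i)H_i\big]=\frac1I\sum_{i<I}\Q\big[\varepsilon_i^+\,\Psi(\widehat w_i)\,h\big(\widehat w_i\Psi(\widehat w_i)\big)H_i\big]+o(1).
\end{equation}

Take $h=H_i=1$, and use \eqref{lln} and $w_N(r)\le\widehat w_i\le w_N(r')$. Letting $N\to\infty$ and then $\delta\to0$, we get
\[
\limsup_N\Q[\Psi(w_N(r))]\le\ee^{-2\lambda}\le\liminf_N\Q[\Psi(w_N(r'))].
\]
This holds for every pair $r<r'$ in $(0,1)$. So $\Q[\Psi(w_N(r))]\to\ee^{-2\lambda}$ for every $r$, which is \eqref{id}. Since $w_N$ is nondecreasing in $r$ and $\Psi'\ge c$,
\begin{equation}\label{flat}
\Q[w_N(r')-w_N(r)]\to0 .
\end{equation}
Consequently $x_{\beta,N}(r)=1-\Q[w_N(1/2)]+o(1)$ for every $r\in(0,1)$.

If $\beta\le\beta_c$, then $\ee^{-2\lambda}=\Psi(0)$, so $\Q[w_N(1/2)]\to0$. If $\beta>\beta_c$, convexity shows that any limit point $x$ of $x_{\beta,N}(r)$ satisfies
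\[
\Psi(1-x)\le\ee^{-2\beta_c}\le x\Psi(0)+(1-x)\Psi(1).
\]
These are the inequalities \eqref{bounds}.
\end{proof}

\section{Proof of Theorem \ref{T2}}\label{S4}

\subsection{An invariance property of the limit}
Call two points \emph{linked} if their distance is at most $\sqrt N$. By Theorem \ref{T1}, with probability tending to one, this is an equivalence relation on $s$ replicas, and $q_{ll'}$ is close to its indicator. Pass to a subsequence along which these random partitions converge in law for every $s$. The limit is an exchangeable partition of the positive integers. By Kingman's theorem \cite[Chapter 2]{Pi}, it is generated by random weights $\xi_1\ge\xi_2\ge\cdots$ with $\sum\xi_k\le1$. Then \eqref{lim} holds as soon as the sum equals $1$.

Let $\xi_*$ be the frequency of the block containing $1$, and let $\xi^\circ$ be the other weights divided by $1-\xi_*$. For a partition $\varpi$ of $\{1,\dots,s\}$, let $R_\varpi(\xi)$ be the probability that $\xi$ generates $\varpi$. Let $H$ be the probability that $s$ samples from $\G(\,\cdot\mid B(v,\sqrt N)^c)$ are linked according to $\varpi$. Put $w=w_N(1/2)$. Then $\Q[w^b(1-w)^sH]$ is the probability of a pattern of links among $1+b+s$ replicas. By polynomial approximation,
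\[
\Q[h(w)H]\to E[h(\xi_*)R_\varpi(\xi^\circ)]
\]
for continuous $h$ vanishing near $1$. For $s=0$, where $H=R_\varpi=1$, this holds for all continuous $h$.

In \eqref{key}, take $r<1/2<r'$, and let $H_i$ be defined as $H$, with $B^i$ in place of $B(v,\sqrt N)$. By \eqref{flat}, uniformly in $i$, the variables $\widehat w_i$ and $H_i$ are close in probability to $w$ and $H$, the latter as long as $w$ stays away from $1$. Using \eqref{lln}, we obtain
\begin{equation}\label{inv0}
\ee^{-2\beta_c}E[h(\xi_*)R_\varpi(\xi^\circ)]=E\big[\Psi(\xi_*)\,h\big(\xi_*\Psi(\xi_*)\big)R_\varpi(\xi^\circ)\big].
\end{equation}

The map $w\mapsto w\Psi(w)$ is a homeomorphism of $[0,1]$ fixing $0$ and $1$. Both $\Psi(0)$ and $\Psi(1)$ differ from $\ee^{-2\beta_c}$. So the case $s=0$ shows that $\xi_*$ has no atom at $0$ or $1$. In particular $\sum\xi_k=1$.

Put $L=2\beta$ and $Y_k=\log(\xi_k/(1-\xi_k))$. Let $\xi^{(k)}$ be the weights other than $\xi_k$, divided by $1-\xi_k$. In the variable $Y$, the map above is the translation by $-L$. The functions $R_\varpi$ determine measures on weights, again by Kingman's theorem. So \eqref{inv0} says that, for all measurable $F\ge0$,
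\begin{equation}\label{inv}
E\sum_kF(Y_k-L,\xi^{(k)})=\ee^{-\alpha L}\,E\sum_kF(Y_k,\xi^{(k)}),
\end{equation}
the sums being over the positive weights. Taking for $F$ the indicator that $\xi^{(k)}$ has a given finite number of positive weights shows that $\xi$ has infinitely many.

\subsection{The Poisson representation}
We use a Poisson approximation in the spirit of \cite{RA}. Let $\mathbb L$ be the infinite measure describing the configuration $\mu=\sum_k\delta_{t+\log\xi_k}$, where $t$ is distributed according to Lebesgue measure. Changing variables to $t+\log(1-\xi_k)$ in \eqref{inv} gives
\begin{equation}\label{inv2}
\int\sum_{y\in\mu}F(y-L,\mu-\delta_y)\,d\mathbb L=\rho\int\sum_{y\in\mu}F(y,\mu-\delta_y)\,d\mathbb L,\qquad\rho=\ee^{-\alpha L}.
\end{equation}

Restrict $\mathbb L$ to the event that the $(K+1)$-th largest point lies in $[-1,0)$. This is a probability measure, under which the normalized exponentials of the points have the law of $\xi$. The event depends only on the negative points and on the number $M$ of nonnegative points. Moreover $M\to\infty$ in probability as $K\to\infty$.

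Label the nonnegative points at random, and write them as $u_i+LG_i$ with $u_i\in[0,L)$ and $G_i$ an integer. By \eqref{inv2}, raising one $G_i$ by one multiplies the measure by $\rho$. So, given $M$, the $u_i$ and the negative points, the $G_i$ are independent, with $P(G_i=j)=(1-\rho)\rho^j$. The conditional mean measure of the nonnegative points is the restriction to $[0,\infty)$ of $\ee^{-\alpha y}\vartheta_K(dy)$, where
\[
\vartheta_K=(1-\rho)\sum_{i\le M}\ee^{\alpha u_i}\sum_{j\in\Z}\delta_{u_i+jL}.
\]

Fix a large number $b$, and on $\{M>b\}$ choose $j$ with $M\rho^j\in(\rho b,b]$. By Le Cam's inequality, the points in $[jL,\infty)$ are within total variation distance $M\rho^{2j}\le b^2/M$ of a Poisson process with this intensity. When $b$ is large, there are many such points with high probability. They then carry almost all the mass of $\xi$, since $\sum\xi_k=1$. The same is true for the full Poisson process, uniformly in $\vartheta_K$. Indeed, the sum of $\ee^y$ over its points below $jL$ has mean at most $Cb\,\ee^{jL}$, whereas its largest term has order $b^{1/\alpha}\ee^{jL}$, and $\alpha<1$.

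Letting $K\to\infty$ and then $b\to\infty$, we find that the law of $\xi$ is a weak limit of mixtures of the laws $\PD(\alpha,\vartheta)$. Multiplying $\vartheta$ by $\rho$ only translates the Poisson process. We may therefore restrict to $\vartheta([0,L))\in[\rho,1]$, a compact set of measures on $\R/L\Z$. The same tail estimate shows that $\vartheta\mapsto\PD(\alpha,\vartheta)$ is continuous on this set. So the mixtures form a closed set, which contains the law of $\xi$.

\subsection{Distance to the Poisson-Dirichlet law}
Let $\mathsf p(n_1,\dots,n_k)$ be the probability that $\xi$ generates a given partition with these block sizes, and let $\nu=\sum n_i$. By \eqref{inv}, there is a nonnegative $L$-periodic measure $\vartheta$, depending only on $n_2,\dots,n_k$, such that
\[
\mathsf p(n_1,\dots,n_k)=\int\frac{\ee^{(n_1-\alpha)y}}{(1+\ee^y)^\nu}\,\vartheta(dy).
\]
The Fourier transform of the integrand is $\Gamma(n_1-\alpha+it)\Gamma(\nu-n_1+\alpha-it)/\Gamma(\nu)$. For $|t|\ge1$, Stirling's formula bounds its modulus by $C_\nu|t|^{\nu-1}\ee^{-\pi|t|}$ times its value at $t=0$, uniformly in $\alpha$. The Poisson summation formula involves the frequencies $t\in(\pi/\beta)\Z$. For $\beta\le1$ it gives
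\[
\mathsf p(n_1,\dots,n_k)=\frac{\vartheta([0,L))}L\,\frac{\Gamma(n_1-\alpha)\Gamma(\nu-n_1+\alpha)}{\Gamma(\nu)}\Big(1+O_\nu\big(\beta^{1-\nu}\ee^{-\pi^2/\beta}\big)\Big).
\]
Compare this with the same formula for $n_1+1$. Given the partition of $\nu$ replicas, the next replica joins a given block of size $n_1$ with probability
\[
\frac{n_1-\alpha}\nu+O_\nu\big(\beta^{-\nu}\ee^{-\pi^2/\beta}\big).
\]
Without the error term, this is the Chinese restaurant rule for $\PD(\alpha)$ \cite[Chapter 3]{Pi}. Coupling the two constructions for $\nu=1,\dots,s-1$ finishes the proof. \qed

\section{The free energy: proof of Theorem \ref{free}}\label{S5}

\subsection{Proof of the upper bound}
With $\lambda=\min(\beta,\beta_c)$, we have $\sum\ee^{\beta\phi_v}\le(\sum\ee^{\lambda\phi_v})^{\beta/\lambda}$. Apply Markov's inequality and \eqref{one}.

\subsection{Proof of the lower bound}
We follow the branching strategy of \cite{BDG,D}, with cuts in place of the Gaussian Markov property. Fix $0<\gamma<1$, a small $\eta>0$, and a square $S\subset(0,1)^2$. Put $\tau=\gamma\beta_c\kappa$, so that $\tau^2/(2\kappa)=\gamma^2\log4$. We show that, with probability tending to one,
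\begin{equation}\label{high}
\#\{v\in V_N\cap NS:\phi_v\ge(\tau-3\eta)n\}\ge N^{2(1-\gamma^2-2\eta)}.
\end{equation}
Since $\tau n=(2\gamma/\beta_c)\log N^2$, the lower bound follows on letting $\eta\to0$ and $\gamma\uparrow\lambda/\beta_c$.

Let $\delta>0$ be small, $m$ large, and $\ell=\lceil\delta m\rceil$. An \emph{individual} of scale $k$, centre $z$ and level $h$ is the region of a cut of the window $(k+\ell,k)$ around $z$, at level $h$. Choose $4^{m-\ell-2}$ points $z'\in B_{k-1}(z)$ such that the boxes $B_{k-m+\ell}(z')$ are disjoint. A point $z'$ gives a \emph{child} of scale $k-m$ if the window $(k-m+\ell,k-m)$ around it is $\lfloor\tau\ell/2\rfloor$-cut, at a level at least $h+(\tau-\eta)m$.

To estimate the probability of this event, consider the averages around $z'$, and put
\[
X_0=A_{k-\ell}-h,\qquad X_1=A_{k-m+\ell}-A_{k-\ell},\qquad X_2=A_{k-m}-A_{k-m+\ell}.
\]
By Proposition \ref{mom}(b), as $k\to\infty$ and then $m\to\infty$, uniformly over the individuals,
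\[
\frac1m\log\E\,\ee^{t_1X_1+t_2X_2}\to\frac\kappa2\big((1-2\delta)t_1^2+\delta t_2^2\big).
\]
The G\"artner-Ellis theorem gives, for $m$ large and $k\ge k_*(m)$,
\[
\p\big(X_1>\tau(m-2\ell),\ X_2>\tau\ell\big)\ge2\cdot4^{-\gamma^2m}.
\]
The individual lies in $B_{k+\ell}(z)$, so Proposition \ref{mom}(a) gives $\p(X_0<-\delta^{1/3}m)\le\exp(-c\delta^{-1/3}m)$. By Lemma \ref{sep}, the probability that $X_2>\tau\ell$ and the window is not cut is at most $C\sqrt\ell\,\ee^{-c(\tau\ell)^2}$. For $\delta$ small and $m$ large, $z'$ therefore gives a child with probability at least $4^{-\gamma^2m}$. The mean number of children is then at least $2\mu$, where $\mu=4^{(1-\gamma^2-\eta)m}\ge2$.

Given the field outside the individuals of one generation, the fields inside them are independent, by (M). Each individual has at most $4^m$ children. By Chebyshev's inequality, a generation of size $Z$ is followed by one of size at least $\mu Z$, except with probability at most $16^m/Z$. Starting from $Z_0$ individuals, this holds at all generations, down to scale $\sqrt n$, except with probability at most $2\cdot16^m/Z_0$.

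To start, fix $K$ distinct points inside $S$, take the vertices nearest to their dilates as centres, and let $k=\lfloor n-\sqrt n\rfloor$. By Proposition \ref{mom}(b) and Lemma \ref{typ}, each of the $K$ windows $(k+\ell,k)$ is $\lfloor\ell^{1/4}\rfloor$-cut with probability at least $1-\epsilon'_\ell-o(1)$, where $\epsilon'_\ell\to0$. So at least $K/2$ are cut, except with probability $2\epsilon'_\ell+o(1)$. Their levels exceed $-\eta n$ with probability tending to one, by Proposition \ref{mom}(a).

We obtain $(1-o(1))n/m$ generations. The last has at least $N^{2(1-\gamma^2-\eta)-o(1)}$ individuals, with levels at least $(\tau-3\eta)n$. By symmetry, the height at the centre of each is at least its level with conditional probability at least $1/2$, independently. So \eqref{high} fails with probability at most $2\epsilon'_\ell+4\cdot16^m/K+o(1)$. Let $N\to\infty$, then $K\to\infty$, then $m\to\infty$. \qed

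\section{Appendix}

Here we prove Proposition \ref{mom}. The first lemma collects known inequalities for Gaussian measures on lattices; see Regev and Stephens-Davidowitz \cite{RS} and also \cite{AHPS}. We recall the proof.

\begin{lemma}\label{ineq}
Let $\phi$ be a random point of a lattice $\mathcal L$, with weight $\ee^{-Q(\phi)/2}$ for a positive definite quadratic form $Q$. Let $X$ be a linear form.

\emph{(a)} $\frac12\Var X\le\log\E\,\ee^X\le\frac12\sup_{h\ne0}X(h)^2/Q(h)$, where $h$ runs over the span of $\mathcal L$.

\emph{(b)} Neither $\E\,\ee^X$ nor $\Var X$ increases when $\mathcal L$ is replaced by a sublattice, or $Q$ by a larger form.
\end{lemma}

\begin{proof}
The upper bound in (a) follows by completing the square and Poisson summation. Let $\phi'$ be an independent copy. Given their common class in $\mathcal L/2\mathcal L$, the points $\phi+\phi'$ and $\phi-\phi'$ are independent and identically distributed. Hence $\E\,\ee^{2X}\ge(\E\,\ee^X)^4$, and iterating gives the lower bound. For any linear form $Y$, the same observation gives
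\[
\operatorname{Cov}(\cosh X,\cos Y)=-2\,\E\Big[\E\big[\sinh\tfrac{X(\phi+\phi')}2\sin\tfrac{Y(\phi+\phi')}2\,\big|\,\text{class}\big]^2\Big]\le0 .
\]
The indicator of a sublattice and a Gaussian factor are both mixtures of functions $\cos Y$. This proves (b).
\end{proof}

The gradient of the field of a network satisfies one linear constraint for each cycle. Keep only the constraints inside given disjoint squares $D$. By Lemma \ref{ineq}, for $\theta$ supported on edges of conductance $J$,
\begin{equation}\label{cutting}
\log\E\,\ee^{\sum\theta_e\nabla_e\phi}\le\sum_D\log\E_D\,\ee^{\sum_{e\subset D}\theta_e\nabla_e\phi}+\frac1{2J}\sum_{\text{other }e}\theta_e^2,
\end{equation}
where $\E_D$ has free boundary conditions. The analogous bound holds for variances.

On a fixed $L\times L$ square, the logarithm equals half the variance plus $O_L(\|\theta\|_\infty^4)$, for bounded $\theta$. If $\theta_e=t\cdot e$ for a constant vector $t$, the variance is $a_LL^2|t|^2$, by the symmetries of the square. In a tiling by such squares, the other edges form a fraction $1/L$ of all edges. Applied to a constant $\theta$ on a large square, \eqref{cutting} gives $\limsup_{L'}a_{L'}\le a_L+C/L$. So the limit $a$ in \eqref{g} exists.

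\begin{proof}[Proof of Proposition \ref{mom}(a)]
At distance $R\ge1$ from $v$, the flux $\theta$ is $O(\Lambda/R)$, and it varies by $O_L(\Lambda/R^2)$ on an $L$-square. Apply \eqref{cutting} to a tiling. The errors are $O_{L,\Lambda}(R^{-3})$ per square, hence summable. We get $\log\E\,\ee^X\le\frac12(a_L+C/L)\mathcal E(X)+C_{L,\Lambda}$, and we take $L$ large. The second bound is \eqref{cutting} with no squares. The case of zero boundary conditions follows from the free one by Lemma \ref{ineq}(b).
\end{proof}

For part (b) we first treat free boundary conditions. The next statement is a Gaussian limit of the kind established in \cite{O1}, and we claim no priority for it. Reflection positivity is also used to obtain Gaussian limits of height functions in \cite{DKLM,O2}. We give a short direct proof of the version we need.

Let $S$ be a closed square with dyadic corners, and let $u$ be Lipschitz and piecewise $C^1$. For the free field on $2^kS\cap\Z^2$, put $X_k(u)=\sum_e\nabla_e[u(2^{-k}\cdot)]\,\nabla_e\phi$.

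\begin{proposition}\label{gff}
For smooth $u$, as $k\to\infty$, both $\Var X_k(u)$ and $2\log\E\,\ee^{X_k(u)}$ converge to $a\int_S|\nabla u|^2$.
\end{proposition}

\begin{proof}
By \eqref{cutting} and Lemma \ref{ineq}(a), for every Lipschitz piecewise $C^1$ function $u$,
\begin{equation}\label{up}
\limsup_k\Var X_k(u)\le\limsup_k2\log\E\,\ee^{X_k(u)}\le a\int_S|\nabla u|^2 .
\end{equation}
Call $u$ \emph{saturated} if $\Var X_k(u)\to a\int_S|\nabla u|^2$ for every $S$. It suffices to show that smooth functions are saturated. We use three facts.

(i) Saturated functions form a vector space, by \eqref{up} and the parallelogram identity. By \eqref{up}, this space is closed, within our class of functions, under local $H^1$ approximation. It contains the constants and, by the definition of $a$, the coordinates $z_1$ and $z_2$.

(ii) If the convergence holds for a square $S$, it holds for every dyadic square $S'\subset S$. To see this, apply \eqref{cutting} with $2^kS'$ and a tiling of the rest by $L$-squares.

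(iii) Let $u$ be saturated and odd under reflection in a line $z_1=c$, $z_2=c$ or $z_1\pm z_2=c$, with $c$ dyadic. Then the function $u^+$, equal to $u$ on one side of the line and to zero on the other, is saturated. Indeed, by (ii) we may assume that $S$ is symmetric. For large $k$, no edge crosses the dilated line. Given the heights on the line, the two halves of the field are independent, and each is distributed as the mirror image of the other. Since $u$ is odd, $X_k(u^+)$ and $X_k(u-u^+)$ have opposite conditional means. Their covariance is thus nonpositive, and $\Var X_k(u)\le2\Var X_k(u^+)$. Together with \eqref{up}, this proves the claim.

By (i) and (iii), the functions $(z_1\pm z_2-c)_+$ are saturated. Hence so is $h(z_1\pm z_2)$ for every smooth $h$, and therefore so is
\[
\sin\big(2^j\pi(z_1-c_1)\big)\sin\big(2^j\pi(z_2-c_2)\big)
\]
for dyadic $c_1,c_2$. This function is odd in each line of a grid of mesh $2^{-j}$. Using (iii) and taking differences, first for two vertical lines and then for two horizontal ones, we see that its restriction to one cell is saturated. Linear combinations of the dyadic translates of this bump approximate, locally in $H^1$, its convolution with any smooth $u$. After normalization, these convolutions converge to $u$ as $j\to\infty$. By (i), $u$ is saturated.
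\end{proof}

Let $X$ be as in \eqref{X}, with fixed coefficients and fixed differences of scales. As $k_0\to\infty$, the flux $\theta$ differs from the discrete gradient of $u_X$ by $o(1)$ in $\ell^2$. So, in the free square $B_{k_0+\ell}$ with $\ell\ge0$ fixed,
\begin{equation}\label{clt}
\Var X\to a\,\mathcal E(X),\qquad\log\E\,\ee^X\to\tfrac a2\mathcal E(X).
\end{equation}

\begin{lemma}\label{typ}
There are numbers $\epsilon'_\ell\to0$ with the following property. Take networks containing $B_k$, with $k\to\infty$, in which $\log\E\,\ee^X\to\frac a2\mathcal E(X)$ for every $X$ involving only the scales $k,\dots,k-\ell$. Then the window $(k,k-\ell)$ is $\lfloor\ell^{1/4}\rfloor$-cut with probability at least $1-\epsilon'_\ell-o(1)$.
\end{lemma}

\begin{proof}
Let $T=\lfloor\ell^{1/4}\rfloor$. The vector $(A_{k-i}-A_k)_{i\le\ell}$ converges to a Gaussian vector. Sample this limit at the first $b$ multiples of $\lfloor\ell^{3/4}\rfloor$, and divide by $\ell^{3/8}$. By \eqref{energy}, as $\ell\to\infty$ we obtain $b$ steps of a Gaussian random walk, which is nondegenerate since $\kappa>0$. As $b$ is arbitrary, the limiting probability that $A_{k-i}-A_k<2T$ for all $4\le i\le\ell$ tends to zero with $\ell$.

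If $(k,k-i)$ is $T$-cut, so is $(k,k-\ell)$. By Lemma \ref{sep}, the probability that some $i$ has $A_{k-i}-A_k\ge2T$ while $(k,k-i)$ is not $T$-cut is at most $C\ell^{3/2}\ee^{-cT^2}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{mom}(b)]
The upper bound follows from \eqref{clt} and Lemma \ref{ineq}(b).

For the lower bound, let $\mathcal N$ be a network containing $B_{k_0+\ell}$, and compare it with the free square $B_{k_0+\ell}$. In the free square, by \eqref{clt} and Lemma \ref{typ}, the window $(k_0+\ell,k_0)$ is $\lfloor\ell^{1/4}\rfloor$-cut except with probability $\epsilon'_\ell+o(1)$. On this event, $X$ is a function of the gradients in the region $W$ of the cut. The network $W$ is obtained from $\mathcal N$ by gluing vertices and increasing conductances. By Lemma \ref{ineq}(b), the conditional second moment of $X$ is at most $\Var_{\mathcal N}X$. The Cauchy-Schwarz inequality then gives
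\[
\Var_{\rm free}X\le\Var_{\mathcal N}X+\big(\epsilon'_\ell+o(1)\big)^{1/2}\big(\E_{\rm free}X^4\big)^{1/2}.
\]
By \eqref{clt}, $\E_{\rm free}X^4\to3a^2\mathcal E(X)^2$. Hence $\Var_{\mathcal N}X\ge(a-2a\sqrt{\epsilon'_\ell})\,\mathcal E(X)-o(1)$, and Lemma \ref{ineq}(a) concludes. The convergence in \eqref{clt} is locally uniform in the $t_i$, by convexity, and therefore so are the two bounds.
\end{proof}

\end{document}
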